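\documentclass[a4paper,10pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\def\R{\mathbb{R}}
\def\Q{\mathbb{Q}}
\def\Z{\mathbb{Z}}
\def\C{\mathbb{C}}
\def\P{\mathbb{P}}
\def\cE{\mathcal{E}}
\def\cS{\mathcal{S}}
\def\h{\mathfrak{h}_0}
\def\ep{\varepsilon}
\def\la{\lambda}
\def\Fut{\mathrm{Fut}}
\def\Ent{\mathrm{Ent}}
\def\Bl{\mathrm{Bl}}
\def\ord{\mathrm{ord}}
\def\vol{\mathrm{vol}}
\def\mult{\mathrm{mult}}

\title[Blocking sections and cscK surfaces]{Blocking sections and the classification of non-rational cscK surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

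\begin{document}

\begin{abstract}
We determine which non-rational compact complex surfaces carry a constant scalar curvature K\"ahler (cscK) metric. The missing case was that of arbitrary iterated blow-ups of ruled surfaces of positive genus. We show that such a surface is cscK in some K\"ahler class if and only if each of its sections acquires a positive self-intersection after suitable fibre components are contracted, the contracted surface being allowed to be singular. We also show that a smooth compact toric surface carries a cscK metric if and only if its automorphism group is reductive.
\end{abstract}

\maketitle

\section{Introduction}

Polarised manifolds with a constant scalar curvature K\"ahler metric (cscK metric) have a separated moduli space \cite{FS,DN}, which Tipler described near a class of symmetric toric surfaces, called foldable \cite{Tip24}. He restricted to that class because a more basic question was open, even in the toric case: which compact complex surfaces carry a cscK metric in some K\"ahler class? For K\"ahler--Einstein metrics, the answer was completed by Tian \cite{Tian}. In this paper, we answer the cscK question for all non-rational surfaces and for all toric surfaces.

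In a fixed polarisation, existence is now known to be equivalent to a uniform stability condition \cite{CC,Li,BJ3,DZ,Tr}. This condition involves infinitely many degenerations, and does not say which polarisation to try. Concrete answers are known for two families of non-rational surfaces. Every K\"ahler surface of non-negative Kodaira dimension is cscK \cite{JSS,SD,AP}, and a minimal ruled surface is cscK exactly when its bundle is polystable \cite{AT}. For blown-up ruled surfaces, many metrics have been constructed from circle actions, stable bundles or stable parabolic structures \cite{LSi,KLP,AP,RS1,RS2}. Rollin \cite{Ro} proved a converse for the special blow-ups attached to parabolic structures, in suitable K\"ahler classes, and Shu \cite{Shu} treated the problem up to deformation. To state the criterion for an arbitrary blow-up, we need the following notion.

\begin{definition}
Let $X\to B$ be a \emph{ruled surface}, that is, a smooth projective surface fibred over a curve with general fibre $\P^1$. A \emph{Mori model} of $X$ is a normal surface $Y$ obtained by contracting all components but one in each fibre. For a section $S\subset X$, let $S_Y^2\in\Q$ be the self-intersection of its image in $Y$. The section $S$ is \emph{blocking} if $S_Y^2\le0$ for every Mori model $Y$.
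\end{definition}

There are finitely many Mori models, and the numbers $S_Y^2$ are read off from $S^2$ and the dual graphs of the fibres, see \eqref{eq:DY}. Our main result is the following.

\begin{theorem}\label{theo:main}
A non-rational compact complex surface $X$ carries a cscK metric if and only if it is one of the following:
\begin{enumerate}
\item[(i)] a K\"ahler surface of non-negative Kodaira dimension,
\item[(ii)] the projectivisation of a polystable rank two bundle over a curve,
\item[(iii)] a non-minimal ruled surface with no blocking section.
\end{enumerate}
\end{theorem}

The new content is the non-minimal ruled case, in both directions. Singular Mori models cannot be left out of the statement.

\begin{example}\label{ex:tangent}
Take a minimal ruled surface of positive genus with a section $S$ such that $S^2=-e\le-2$. Choose a smooth germ of curve simply tangent to a fibre, away from $S$, and blow up its first $k\ge2$ infinitely near points. The resulting surface is cscK if and only if $k>4e$ (see Section \ref{sec:trees}). Yet, for every $k$, it has only two smooth minimal models, and $S$ destabilises both of them.
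\end{example}

\begin{remark}
On a non-minimal ruled surface, a blocking section is the only horizontal curve of negative self-intersection, by Lemma \ref{lem:classes}. In positive genus, the surface is therefore cscK as soon as it has no negative section, or two negative horizontal curves.
\end{remark}

For rational surfaces, a much shorter argument gives the following.

\begin{theorem}\label{theo:toric}
Every iterated blow-up of the del Pezzo surface of degree six carries a cscK metric. A smooth compact toric surface carries a cscK metric if and only if its automorphism group is reductive.
\end{theorem}

\begin{remark}
This settles the classification left open in \cite{Tip14,Tip24}. It also provides the non-foldable examples asked for in \cite{Tip24}. For instance, the blow-up of the del Pezzo surface of degree six at a torus fixed point is cscK, and its fan has seven rays, hence no rotational symmetry.
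\end{remark}

We now outline the proof of Theorem \ref{theo:main}. We use the divisorial stability of Boucksom and Jonsson \cite{BJ2}, which implies existence by a theorem of Li \cite{Li}. On a surface, the relevant invariant is the integral of a quadratic expression along a path of nef classes. Given a blocking section and any polarisation, we build a destabilising path by potential theory on the dual trees of the fibres. If there is no blocking section, gluing theorems reduce the problem to the case where a section only just becomes positive on a singular Mori model. There is then no known metric to perturb. We write down a polarisation and prove its stability directly, using the Hodge index theorem and adjunction to control all curves at once.

Section \ref{sec:background} contains the analytic input and the stability criterion. In Section \ref{sec:ruled}, we prove Theorem \ref{theo:toric} and reduce Theorem \ref{theo:main} to two propositions, which are proved in Sections \ref{sec:obstruction} and \ref{sec:existence}. Section \ref{sec:discussion} discusses what remains open.

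\subsection*{Notations}
We write $\h(X)$ for the Lie algebra of holomorphic vector fields with zeros. For a ruled surface, $g$ is the genus of the base and $F$ the class of a fibre. Curves are reduced and irreducible, and the \emph{degree} of a horizontal curve $C$ is $C\cdot F$. A divisor and its pullbacks to higher models are denoted by the same letter, and $\equiv$ is numerical equivalence.

\section{Background on cscK metrics and stability}\label{sec:background}

\subsection{Blow-ups and deformations}
If $X$ is cscK, then $\h(X)$ is reductive by the Matsushima--Lichnerowicz theorem. By a \emph{maximal torus} we mean a maximal compact torus in the group generated by $\h(X)$. An extremal metric in a class $\Omega$, invariant under a maximal torus, is cscK when the Futaki invariant $\Fut_\Omega$ vanishes on the Lie algebra of that torus. We will use two perturbation theorems. The second extends the gluing results of \cite{AP,APS}.

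\begin{theorem}[\cite{LS}]\label{theo:LS}
Let $\Omega$ be a cscK class on $X$. If the derivative of $\Fut$ at $\Omega$ defines an injective map $\h(X)\to H^{1,1}(X,\C)^*$, then every small deformation of $X$ is cscK. If $\h(X)=0$, every K\"ahler class near $\Omega$ is cscK.
\end{theorem}

\begin{theorem}[{\cite[Corollary B]{BJT}}]\label{theo:BJT}
Let $\Omega$ contain an extremal metric invariant under a maximal torus $T$. Blow up finitely many $T$-fixed points, with exceptional divisors $E_i$. Then $\Omega'-\sum\ep_iE_i$ contains a $T$-invariant extremal metric whenever all $\ep_i$ are positive and $(\Omega',\ep)$ is close enough to $(\Omega,0)$.
\end{theorem}

\begin{proposition}\label{prop:blowup}
Let $X_0$ be a compact cscK surface.
\begin{enumerate}
\item[(i)] If $\h(X_0)=0$, every iterated blow-up of $X_0$ is cscK.
\item[(ii)] Suppose that $X_0$ is projective. Let $T$ be a maximal torus preserving the metric, with moment map $\mathsf m$ of mean zero. Let $p_1,\dots,p_r$ be distinct fixed points such that $0$ is interior to the convex hull of the $\mathsf m(p_i)$. Then every iterated blow-up of $X_1=\Bl_{p_1,\dots,p_r}X_0$ is cscK.
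\end{enumerate}
\end{proposition}

\begin{proof}
Part (i) is the theorem of Arezzo and Pacard \cite{AP}. For (ii), call a $T$-equivariant iterated blow-up of $X_0$ \emph{flexible} if it has a cscK class at which $\Omega\mapsto\Fut_\Omega\in\mathfrak t^*$ is a submersion. The torus $T$ stays maximal on these surfaces.

By localisation, the Futaki invariant on a blow-up at fixed points is a smooth function of $(\Omega',\ep)$ up to $\ep=0$, where it equals $\Fut_{\Omega'}$. On $X_1$, for the given cscK class, it equals $c\sum\ep_i\mathsf m(p_i)+O(|\ep|^2)$ with $c\neq0$. The linear part is surjective and its kernel meets the positive orthant. So there are regular zeros with all $\ep_i>0$ arbitrarily near $0$, and $X_1$ is flexible by Theorem \ref{theo:BJT}. If we blow up a fixed point of a flexible surface, the implicit function theorem gives regular zeros $\Omega(\ep)-\ep E$ with $\Omega(\ep)\to\Omega$. The blow-up is thus flexible too.

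On a flexible surface, $\h$ is reductive and the characters $\Fut_\Omega$ span $\mathfrak t^*$. Hence $\h=\mathfrak t\otimes\C$, and Theorem \ref{theo:LS} applies. Finally, sequences of $n$ blow-ups of $X_1$ are parametrised by a smooth projective variety, with a smooth universal family and an action of $T^\C$. Every orbit closure contains a fixed point. So each iterated blow-up of $X_1$ is an arbitrarily small deformation of an equivariant one, and is cscK.
\end{proof}

\subsection{Stability on surfaces}
Let $X$ be a smooth projective surface and $L$ an ample $\Q$-divisor. We recall some facts from \cite{BJ1,BJ2}. Take distinct divisorial valuations $v_i$, possibly including the trivial one, and real numbers $t_i$. Let $\cS_L(t)$ be the volume, or mean value, of the filtration $\min_i(v_i+t_i)$. Its Monge--Amp\`ere measure is $\mu=\sum_i\mu_i\delta_{v_i}$ with $\mu_i=\partial_{t_i}\cS_L(t)$, and every divisorial measure arises in this way. The energy
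$$\|\mu\|_L=\max_{t'}\Big(\cS_L(t')-\sum\mu_it_i'\Big)$$
is attained at $t'=t$, and for fixed $\mu$ it is differentiable in $L$. With $A_X$ the log discrepancy, set
$$\Ent(\mu)=\sum\mu_iA_X(v_i),\qquad\beta(\mu)=\Ent(\mu)+\frac{d}{ds}\Big|_{s=0}\|\mu\|_{L+sK_X}.$$
One has $\Ent\ge\delta\|\cdot\|_L$ for some $\delta>0$.

\begin{theorem}\label{theo:YTD}
{\rm(i)} \cite{Li,BJ2} If $\beta\ge c\|\cdot\|_L$ on divisorial measures for some $c>0$, then $(X,L)$ is uniformly K-stable and $L$ is a cscK class.

{\rm(ii)} \cite{BDL,BHJ} If $L$ is a cscK class and $\h(X)=0$, then $(X,L)$ is uniformly K-stable, that is, such an inequality holds for the measures of ample test configurations.
\end{theorem}

Set $\sigma=K_X\cdot L/L^2$. A \emph{slice} is an effective $\R$-divisor $N$ on a smooth model $X'\to X$ such that $P=L-N$ is nef. For $0\le\theta\le1$, put
$$A=K_{X'/X}+N_{\rm red},\qquad G_\theta(N)=(K_X+\theta A)\cdot P-\sigma P^2.$$
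An exceptional curve $E$ not contained in $N$ has $0\le P\cdot E=-N\cdot E\le0$. Hence $A\cdot P=\sum_{E\subset N}A_X(E)\,P\cdot E$. This is non-negative and unchanged on higher models.

A \emph{profile} is a family of slices $(N_\la)_{0\le\la<1}$ on one model, with $N_0=0$, whose coefficients are convex functions of $\la$. In particular, the supports increase with $\la$. A profile is \emph{rational} if it is piecewise affine on $[0,1]$ with rational data. The next criterion extends the formulas of Ross--Thomas \cite{RT} and Dervan--Legendre \cite{DL} to several valuations.

\begin{proposition}\label{prop:criterion}
{\rm(i)} Suppose that, for some $\theta<1$, every profile satisfies $\int_0^1G_\theta(N_\la)\,d\la\ge0$. Then $L$ is a cscK class and $\h(X)=0$.

{\rm(ii)} If $L$ is a cscK class and $\h(X)=0$, then every non-zero rational profile satisfies $\int_0^1G_1(N_\la)\,d\la>0$.
\end{proposition}

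\begin{proof}
Normalise $\min t_i=0$, and write the non-trivial $v_i$ as $c_i\,\ord_{E_i}$ on a model $X'$. Let $\Gamma_\la$ be the smallest divisor such that $\Gamma_\la\ge c_i^{-1}(\la-t_i)_+E_i$ for all $i$. Then
$$\cS_L(t)=\frac1{L^2}\int_0^{\la_1}\vol(L-\Gamma_\la)\,d\la,$$
where $\la_1$ is the first time at which $L-\Gamma_\la$ is not big, or the weight $t_i$ of the trivial valuation if that is smaller. Let $N_\la$ be the sum of $\Gamma_\la$ and the negative part of the Zariski decomposition of $L-\Gamma_\la$. It is the smallest slice that is at least $\Gamma_\la$, so it is convex in $\la$. After rescaling time, it is a profile.

The differential of the volume at $L-\Gamma_\la$ is $2P_\la$. Thus $\mu_i=\frac2{c_iL^2}\int P_\la\cdot E_i\,d\la$, integrated over the times when the $i$-th condition gives the coefficient of $E_i$ in $\Gamma_\la$ and this coefficient is positive. Components of $N_\la$ that are not in $\Gamma_\la$ are orthogonal to $P_\la$. Moreover, $\|\mu\|_L$ and $\cS_L(t)$ have the same derivative in $L$, since their difference is minimal at $L$. We obtain
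\begin{equation}\label{eq:beta}
\Ent(\mu)=\frac2{L^2}\int_0^{\la_1}A_\la\cdot P_\la\,d\la,\qquad\beta(\mu)=\frac2{L^2}\int_0^{\la_1}G_1(N_\la)\,d\la.
\end{equation}
Under the assumption of (i), $\beta\ge(1-\theta)\Ent$, so Theorem \ref{theo:YTD} applies. Uniform K-stability excludes $\C^*$-actions, so the reductive algebra $\h(X)$ is zero.

Every rational profile arises as above with $\Gamma_\la=N_\la$, by taking one valuation for each affine piece of each coefficient, and giving weight $1$ to the trivial valuation. The potential of this filtration is $v\mapsto\max_\la(\la-v(N_\la))$, a maximum over finitely many rational $\la$. As $-N_\la$ is nef over $X$, a multiple of $N_\la$ is cut out by an ideal sheaf of $X$. So the potential comes from a non-trivial test configuration with nef line bundle. This is a limit of ample test configurations with the same total space, and the invariants are intersection numbers. Hence (ii) follows from Theorem \ref{theo:YTD}.
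\end{proof}

Convexity of profiles will be used through the following observation.

\begin{lemma}\label{lem:convex}
Let $f$ be bounded and piecewise continuous on $[0,x_1]$, with $f(0)\ge0$ and $\int_0^xf\ge0$ for all $x$. If $x:[0,\la_1)\to[0,x_1]$ is convex and $x(0)=0$, then $\int_0^{\la_1}f(x(\la))\,d\la\ge0$.
\end{lemma}

\begin{proof}
The image of Lebesgue measure under $x$ is the sum of an atom at $0$ and a measure with non-increasing density.
\end{proof}

\section{Ruled surfaces and their classification}\label{sec:ruled}

\subsection{The trees of the fibres}\label{sec:trees}
Fix a ruled surface $X$ and a section $S$. The dual graph of a fibre $F_b=\sum m_vE_v$ is a tree. Its \emph{root} $o$ is the component meeting $S$, and $m_o=1$. As in \cite{FJ}, give the edge $vw$ the length $1/(m_vm_w)$. The \emph{depth} $\alpha(x)$ of a point is its distance to the root. We say that $y$ is \emph{above} $x$ if $x\in[o,y]$, and write $x\wedge y$ for the deepest common point of $[o,x]$ and $[o,y]$.

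A function $n$ that is affine on the edges defines a divisor $[n]=\sum n(v)m_vE_v$. Since $F_b\cdot E_w=0$, we have
$$[n]\cdot m_wE_w=\Delta n(w),$$
where $\Delta n(w)$ is the sum of the outgoing slopes at $w$. If a Mori model $Y$ keeps the components $v_b$, it follows that the pullback of the image of $S$, and its square, are
\begin{equation}\label{eq:DY}
D_Y=S+\sum_b[\alpha(v_b)-\alpha(v_b\wedge\cdot)],\qquad S_Y^2=S^2+\sum_b\alpha(v_b).
\end{equation}
So $S$ is blocking if and only if $S^2+\sum_b\alpha_b\le0$, where $\alpha_b$ is the maximal depth in $F_b$. In Example \ref{ex:tangent}, there are two components of multiplicity one, at depths $0$ and $1$, and components of multiplicity two at depths $j/4$ for $2\le j\le k$. The other sections are already positive on the initial surface. This gives the threshold $4e$.

A singular fibre can be blown down to any component of multiplicity one. Blow down every fibre to its root, and let $\cE_j=[\phi_j]$ be the total exceptional divisors of this sequence. The blow-up of a node subdivides an edge without changing its length, and every rational point of an edge becomes a vertex after finitely many such blow-ups. The blow-up of a \emph{free} point of $E_v$, that is, a point on no other component, attaches at $v$ a new \emph{segment} of length $m_v^{-2}$, whose end has multiplicity $m_v$. Induction on the blow-ups gives
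\begin{equation}\label{eq:phi}
\alpha(v\wedge w)=\sum_j\phi_j(v)\phi_j(w)
\end{equation}
for all vertices. In particular $m_v^2\alpha(v)\in\Z$. Set
$$\Lambda=\sum_j\phi_j,\qquad a(v)=\Lambda(v)+\frac1{m_v}.$$
The same induction shows that $a$ is affine with slope $m_v$ on each segment attached at $v$, compatibly with subdivisions.

Finally, for any class $P$, with $d=P\cdot F$ and $c_j=P\cdot\cE_j$, we have
\begin{equation}\label{eq:identity}
d\,K_X\cdot P+P^2=(2g-2)d^2+\sum_jc_j(d-c_j).
\end{equation}
This is immediate on a minimal ruled surface, and each blow-up adds $dc_j-c_j^2$. If $P$ is non-negative on vertical curves, then $0\le c_j\le d$, so the right-hand side is non-negative for $g\ge1$.

\subsection{Proof of the classification}
\begin{definition}
A non-minimal ruled surface $W$ is \emph{critical} if it has a section $S$ and a Mori model $Y$ such that $W\to Y$ contracts no $(-1)$-curve, $S_Y^2>0$, and $S_{Y'}^2\le0$ for every other Mori model $Y'$ of $W$.
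\end{definition}

\begin{proposition}\label{prop:obstruction}
A non-minimal ruled surface of genus $g\ge1$ with a blocking section has no cscK metric.
\end{proposition}

\begin{proposition}\label{prop:critical}
A critical surface $W$ of genus $g\ge1$ is cscK, and $\h(W)=0$.
\end{proposition}

\begin{proof}[Proof of Theorem \ref{theo:main}, assuming both propositions]
A non-rational K\"ahler surface either has non-negative Kodaira dimension or is ruled with $g\ge1$. In the first case, its minimal model is cscK \cite{JSS,SD} and has $\h=0$, so Proposition \ref{prop:blowup} applies. Minimal ruled surfaces are treated in \cite{AT}. By Proposition \ref{prop:obstruction}, it remains to find a cscK metric on a surface $X$ as in (iii).

The projectivisation of a stable bundle is cscK and has $\h=0$. So we may assume that every smooth Mori model of $X$ has a section of non-positive square. The smooth Mori models correspond to choices of components of multiplicity one. They are connected by elementary transformations whose graphs are dominated by $X$, and each such transformation changes the square of a section by $\pm1$. As $X$ is not minimal, on one of these models all sections have odd square. Hence some section $S$ has negative square on it.

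Among the Mori models $Y$ with $S_Y^2>0$, choose one whose minimal resolution $W$ has the least Picard number. Suppose first that $Y$ is singular. In each singular fibre of $W$, the component kept by $Y$ is the only $(-1)$-curve. Every other Mori model of $W$ contracts one of these curves, so it has a smaller minimal resolution. Thus $W$ is critical, and $X$ is cscK by Propositions \ref{prop:critical} and \ref{prop:blowup}.

Suppose now that $Y$ is smooth. Then there are three consecutive smooth models $Y_{-1},Y_0,Y_1$ on which $S^2=-1,0,1$. The transformations from $Y_0$ to $Y_{-1}$ and $Y_1$ have centres $p\in S$ and $p'\notin S$, and $X$ dominates $\Bl_{p,p'}Y_0$. On $Y_1$ there is a section $S'$ with $S'^2\le-1$. From $2S\cdot S'=S^2+S'^2$, we get $S'^2=-1$ and $S\cap S'=\emptyset$. Back on $Y_0$, the sections $S$ and $S'$ are disjoint with square zero, and $p'\in S'$. So $Y_0$ is the projectivisation of a sum of two line bundles of equal degree. It has a cscK metric invariant under the circle that fixes $S$ and $S'$. This circle is a maximal torus, and its moment map has opposite signs at $p$ and $p'$. We conclude by Proposition \ref{prop:blowup}.
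\end{proof}

\subsection{Toric surfaces}
\begin{proof}[Proof of Theorem \ref{theo:toric}]
The first statement is Proposition \ref{prop:blowup} for the three fixed points of $\P^2$. Let $X$ be toric with reductive automorphism group, and different from the cscK surfaces $\P^2$ and $\P^1\times\P^1$. By \cite{Nill}, as recalled in \cite{Tip24}, $X$ has no Demazure root. So all its invariant curves have negative square.

As $X$ dominates a Hirzebruch surface, we may assume that its fan contains the rays $\pm(0,1)$. Its rays of the form $(1,a)$ and $(-1,b)$ then fill intervals of integers $a_-\le a\le a_+$ and $b_-\le b\le b_+$. Both invariant fibres are singular, so $a_-<a_+$ and $b_-<b_+$. The invariant sections have squares $a_-+b_-$ and $-(a_++b_+)$, so
$$a_-+b_-\le-1\le(a_+-1)+(b_+-1).$$
We can therefore choose $a_-\le a<a_+$ and $b_-\le b<b_+$ with $a+b=-1$. The fan contains the six rays $\pm(0,1)$, $\pm(1,a)$, $\pm(1,a+1)$, which define the del Pezzo surface of degree six. Hence $X$ is cscK. The converse is the Matsushima--Lichnerowicz theorem.
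\end{proof}

\section{The obstruction}\label{sec:obstruction}

\subsection{Measures on a tree}
For a measure $\mu$ on the vertices of a fibre, of total mass $|\mu|$, set
$$U_\mu(x)=\int\alpha(x\wedge v)\,d\mu(v),\qquad I(\mu)=\int U_\mu\,d\mu,\qquad\Lambda(\mu)=\int\Lambda\,d\mu.$$
Then $\Delta U_\mu=|\mu|\delta_o-\mu$. A class $P$ defines on each fibre the measure $\mu_b=\sum_v(P\cdot m_vE_v)\delta_v$.

\begin{lemma}\label{lem:classes}
Let $d=P\cdot F$ and $w=P\cdot S$. Then
$$P^2=2dw-d^2S^2-\sum_bI(\mu_b),\qquad K_X\cdot P=-2w+(2g-2+S^2)d+\sum_b\Lambda(\mu_b).$$
If $S$ is blocking and $P$ is non-negative on $S$ and on vertical curves, then $P$ is nef.
\end{lemma}

\begin{proof}
Testing against $S$ and the vertical curves gives $P\equiv dS+(w-dS^2)F-\sum[U_{\mu_b}]$. Also $K_X\equiv-2S+(2g-2+S^2)F+\sum\cE_j$. The formulas follow. Under the last assumption, $U_{\mu_b}\le d\alpha_b$ and $\sum\alpha_b\le-S^2$. So $P$ is numerically equivalent to an effective divisor supported on curves on which it is non-negative.
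\end{proof}

We now work in one fibre, of maximal depth $\alpha_*$. Let $V$ be a non-empty set of vertices, all above some point of depth greater than $\alpha_*/2$. Solving the Dirichlet problem between $o$ and $V$ gives the \emph{equilibrium measure} $\nu_V$. It is the probability measure on $V$ whose potential equals a constant $I_V$ on $V$. We have $U_{\nu_V}\le I_V$ everywhere, and $I_V$ is the minimum of $I$ over probability measures on $V$.

Let $z$ be the deepest point with $V$ above it, and choose $v,v'\in V$ with $v\wedge v'=z$. Testing with $\frac12(\delta_v+\delta_{v'})$ gives $\alpha(z)\le I_V\le\frac12(\alpha_*+\alpha(z))$. So there is a rational point $s_V\in(o,z]$ with
$$\alpha(s_V)=2I_V-\alpha_*.$$
If $V'\subset V$, then $s_{V'}$ is above $s_V$. If $|V|\ge2$, then $I_V<\alpha_*$.

\begin{lemma}\label{lem:key}
If $|V|\ge2$, then $a(s_V)\le\Lambda(\nu_V)$.
\end{lemma}

\begin{proof}
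Write $\nu=\nu_V$. The point $s_V$ lies on a segment attached at a vertex $v\neq s_V$, created by blowing up a free point $q_1\in E_v$. Set $m=m_v$ and $h=m^2(\alpha_*-\alpha(v))\ge1$. Let $q_j$ run over the blown-up points equal or infinitely near to $q_1$, and put $x_j=m\int\phi_j\,d\nu$. All other functions $\phi_j$ are equal to $\phi_j(v)$ on $V$. By \eqref{eq:phi},
$$I_V=\alpha(v)+\frac1{m^2}\sum x_j^2,\qquad\Lambda(\nu)=a(v)-\frac1m+\frac1m\sum x_j.$$
Since $a(s_V)=a(v)+m(\alpha(s_V)-\alpha(v))$, we have to show that
\begin{equation}\label{eq:NF}
\sum x_j(1-2x_j)\ge1-h.
\end{equation}

As $\nu$ is a probability measure, the $x_j$ lie in $[0,1]$ and satisfy the proximity inequalities. Namely, the sum of the $x_j$ over the points on strict transforms of the exceptional curve of $q_i$ is at most $x_i$, and the sum over the points on strict transforms of $E_v$ is at most $1$. Hence the points with $x_j>\frac12$ form a chain $q_1,\dots,q_n$ of successive free points. The last one creates a vertex $w$ of depth $\alpha(v)+n/m^2$, so $h\ge n$. These $n$ terms of \eqref{eq:NF} are at least $-1$ and the others are non-negative. This proves \eqref{eq:NF} if $h\ge n+1$, in particular if $n=0$.

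Otherwise, no free point of $E_w$ is blown up, so no other vertex is above $w$. The proximity inequalities now give $x_j\le1-x_n$ for all points outside the chain. If $x_n=1$, then $\nu=\delta_w$, which forces $V=\{w\}$. So $x_n<1$. The inequality $U_\nu(w)\le I_V$ reads $\sum_{i\le n}x_i\le\sum x_j^2$. Writing $\sum'$ for the sum outside the chain, we get $\sum'x_j^2\ge x_n(1-x_n)$, and therefore
$${\sum}'x_j(1-2x_j)\ge\Big(\frac1{1-x_n}-2\Big){\sum}'x_j^2\ge x_n(2x_n-1).$$
This cancels the $n$-th term, so the left-hand side of \eqref{eq:NF} is at least $1-n\ge1-h$.
\end{proof}

The next lemma produces the vertical part of the destabilising profile. We subdivide the tree so that the points $s_V$ are vertices.

\begin{lemma}\label{lem:sweep}
Let $\mu$ be a rational probability measure with support $V$ as above. There are a rational number $\rho\in[I_V,\alpha_*]$ and a rational piecewise affine path $(\mu_\la)_{0\le\la\le1}$ of non-negative measures of mass $1-\la$, supported above $s_V$ and starting at $\mu$, such that:
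\begin{enumerate}
\item[(i)] the function $n_\la=\rho\la+U_{\mu_\la}-U_\mu$ is non-negative and convex in $\la$;
\item[(ii)] $\displaystyle\int_0^1\Big(\Lambda(\mu_\la)+\sum_{n_\la(v)>0}\frac{\mu_\la(v)}{m_v}\Big)d\la\le\frac12\Lambda(\mu)$;
\item[(iii)] $\Psi=\int_0^1I(\mu_\la)\,d\la-\frac12I(\mu)+\frac\rho6$ satisfies $-\frac16(\alpha_*-\rho)\le\Psi\le0$.
\end{enumerate}
\end{lemma}

\begin{proof}
We use induction on $|V|$. If $\mu=\delta_v$, take $\rho=\alpha(v)$ and $\mu_\la=(1-\la)\delta_v$. Then $n_\la(v)=0$ and $\Psi=0$.

Let $|V|\ge2$, $\nu=\nu_V$ and $s=s_V$. Subtracting the largest possible multiple of $\nu$, write $\mu=(1-u)\nu+u\mu'$, where $0\le u<1$ and $\mu'$ is a probability measure with support $V'\subsetneq V$. If $u=0$, take for $\mu'$ any Dirac mass in $V$. Let $\rho',\mu'_\tau,n'_\tau,\Psi'$ be given by induction.

Subtracting the same constant from $\alpha$ and $\rho$ changes neither $n_\la$ nor $\Psi$. So we normalise $\alpha(s)=0$. Then $I_V=\alpha_*/2>0$ and $\alpha_*/2\le\rho'\le\alpha_*$. Set
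$$\rho=(1-u)\alpha_*+u\rho',\qquad\la_0=\frac{(1-u)\alpha_*}{2\rho},\qquad\text{so that}\quad1-2\la_0=\frac{u\rho'}\rho.$$
On the three intervals $[0,\la_0]$, $[\la_0,1-\la_0]$ and $[1-\la_0,1]$, consider respectively the measures
$$(1-u)\Big(1-\frac\la{\la_0}\Big)\nu+u\mu',\qquad u\mu'_\tau\ \text{ with }\tau=\frac{\la-\la_0}{1-2\la_0},\qquad0.$$
The middle interval is omitted if $u=0$. Define $\mu_\la$ by adding $\omega(\la)\delta_s$, so that the mass is $1-\la$. The function $\omega$ is affine on each interval, with values $0$, $1-u-\la_0$, $\la_0$, $0$ at the endpoints. It is non-negative because $2\rho\ge\alpha_*$, and $\int\omega=\frac12(1-u)(1-\la_0)$.

We check (i). At a point $x$ not above $s$, we have $n_\la(x)=\la(\rho-\alpha(x\wedge s))\ge0$. Above $s$, the function $n_\la$ equals, on the three intervals,
$$\rho\la(1-U_\nu/I_V),\qquad n_{\la_0}+un'_\tau,\qquad\rho\la-U_\mu.$$
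The first expression is non-negative and vanishes on $V$. At $\la_0$, the left derivative in $\la$ is harmonic away from $V\cup\{s\}$, equals $\rho$ at $s$, and vanishes on $V$. The right derivative is $(\rho/\rho')\dot n'_0$. It is non-negative and equals $\rho$ at $s$. It is superharmonic away from $V'\cup\{s\}$, since $\dot\mu'_0\ge0$ there. By the minimum principle, the right derivative is at least the left one. At $1-\la_0$, the left derivative is at most $\rho$, since $\dot\mu'_1\le0$, and the right derivative is $\rho$. This proves (i).

For (ii), suppose that $\mu'_\tau(v)>0$ and $n'_\tau(v)=0$. Then $\mu'(v)-\mu'_\tau(v)=\Delta n'_\tau(v)\ge0$, so $v\in V$ and $n_\la(v)=0$. The induction hypothesis can thus be used on the middle interval. The integral in (ii) is at most
$$\frac{\la_0}2(1-u)\Lambda(\nu)+\frac u2\Lambda(\mu')+a(s)\int\omega=\frac12\Lambda(\mu)-\big(\Lambda(\nu)-a(s)\big)\int\omega,$$
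and Lemma \ref{lem:key} gives (ii).

For (iii), the mass at $s$ does not contribute to $I$, and $I((z-u)\nu+u\mu')=I_V(z^2-u^2)+u^2I(\mu')$. Integrating gives
\begin{align*}
6\Psi-6u^2(1-2\la_0)\Psi'&=\alpha_*(1-u)\Big(\la_0(1+2u)-\frac32(1+u)\Big)-u^2(1-2\la_0)\rho'+\rho\\
&=\rho(1-\la_0)(1-u-2\la_0)\\
&=-(1-\la_0)(1-u)(\alpha_*-\rho).
\end{align*}
As $\alpha_*-\rho=u(\alpha_*-\rho')$, we get $0\le-6\Psi\le(1-u)(\alpha_*-\rho)+u^2(\alpha_*-\rho')=\alpha_*-\rho$.
\end{proof}

\subsection{Proof of Proposition \ref{prop:obstruction}}
Suppose that $L$ is a cscK class, normalised by $L\cdot F=1$. As $h^{2,0}(X)=0$, it is an ample $\R$-divisor class. By \eqref{eq:identity}, $\sigma\ge-1$.

\emph{First case: $\h(X)=0$.} By Theorem \ref{theo:LS}, we may assume that $L$ is rational. Blowing up the point where $S$ meets a fibre lowers $S^2$ by one and raises all depths in that fibre by one, so the strict transform of $S$ is still blocking. After enough such blow-ups, Lemma \ref{lem:sweep} applies to the measure of $L$ in every singular fibre. On the resulting model, with $S$ now denoting the strict transform, set
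$$N_\la=\la S+\sum_b[n_{b,\la}],\qquad\delta=-S^2-\sum_b\rho_b\ \ge\ \sum_b(\alpha_b-\rho_b)\ \ge\ 0.$$
The class $P_\la=L-N_\la$ has measures $\mu_{b,\la}$, and $P_\la\cdot S=L\cdot S+\delta\la$. It is nef by Lemma \ref{lem:classes}, so $(N_\la)$ is a rational profile. Lemmas \ref{lem:classes} and \ref{lem:sweep} give
$$\int_0^1(K_X+A_\la)\cdot P_\la\,d\la\le\frac12K_X\cdot L-\frac\delta2,\qquad\int_0^1P_\la^2\,d\la-\frac12L^2=\frac\delta6-\sum_b\Psi_b\in\Big[0,\frac\delta3\Big].$$
Since $\sigma\ge-1$, we obtain $\int_0^1G_1(N_\la)\,d\la\le-\delta/6\le0$. This contradicts Proposition \ref{prop:criterion}.

\emph{Second case: $\h(X)\ne0$.} By reductivity, $X$ has an effective $\C^*$-action. It preserves each fibre because $g\ge1$, and it fixes $S$ because $S^2<0$. The singular fibres are then chains joining $S$ to a second fixed section \cite{OW}. All their segments have multiplicity one, so $a=1+\alpha$. In particular $m_v\alpha(v)$ and $\alpha_b$ are integers, and
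\begin{equation}\label{eq:chain}
1/m_v\le\alpha_b-\alpha(v)\quad\text{unless $v$ is the last vertex of the chain.}
\end{equation}
Write the measures of $L$ as $\int_0^1\delta_{v_b(t)}dt$, with $v_b(t)$ moving away from the root as $t$ grows. Let $Y(t)$ be the corresponding Mori model, and let $\delta(t)=-S_{Y(t)}^2\ge\sum_b(\alpha_b-\alpha(v_b(t)))$. By Lemma \ref{lem:classes}, the positive part of $L-\la S$ is $P_\la=L-\int_0^\la D_{Y(t)}dt$. It satisfies $\frac d{d\la}P_\la\cdot S=\delta(\la)$ and $\frac d{d\la}P_\la^2=-2P_\la\cdot S$. Using $\Lambda=1+\alpha-1/m$, we find
\begin{align*}
\int_0^1P_\la^2\,d\la-\frac12L^2&=\int_0^1t(1-t)\delta(t)\,dt,\\
\int_0^1(K_X+S)\cdot P_\la\,d\la-\frac12K_X\cdot L&=-\frac12\int_0^1\delta(t)\,dt+\sum_b\int_0^1\frac{\frac12-t}{m_{v_b(t)}}\,dt.
\end{align*}
The last vertex of a chain occupies a final interval of times, so its contribution to the last sum is non-positive. By \eqref{eq:chain}, and since $\delta>0$ near $t=0$,
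$$\int_0^1G_1\,d\la\le\int_0^1\Big(\big(\tfrac12-t\big)_+-\tfrac12+t(1-t)\Big)\delta(t)\,dt<0.$$
The valuation $\ord_S$ defines the product test configuration of the action. By \eqref{eq:beta}, this integral is thus the Futaki invariant of the action, up to a non-zero normalising factor. This holds for rational $L$, and for all $L$ by continuity. So the Futaki invariant does not vanish, a contradiction.\qed

\section{CscK metrics on critical surfaces}\label{sec:existence}

\subsection{The fibres of a critical surface}
Let $(W,S,Y)$ be critical, with $g\ge1$. Put $D=D_Y$ and $\ep=D^2>0$. Each singular fibre $F_i$ contains a unique $(-1)$-curve $E_i$, the one kept by $Y$. Its multiplicity $m_i$ is at least $2$, since otherwise the fibre could be blown down to $E_i$. Set $m=\max m_i$.

\begin{lemma}\label{lem:fibres}
{\rm(i)} The fibre $F_i$ is obtained by at least five blow-ups. The last one is at a free point of a component $E_i'$, and $\ep\le m_i^{-2}$.

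{\rm(ii)} The divisor $D_i=D-m_i^{-2}(F_i-m_iE_i)$ is effective. Its coefficient is zero along $E_i$ and $E_i'$, and at least $1/m_i$ along the other components of $F_i$. All its non-zero coefficients are at least $1/m$.

{\rm(iii)} For each $\cE_j$ in $F_i$, we have $F_i-\cE_j\ge E_i+E_i'$. Also $\cE_j\ge E_i+E_i'$, unless $\cE_j=E_i$.
\end{lemma}

\begin{proof}
As there is only one $(-1)$-curve, each centre lies on the previous exceptional curve, and the second centre is the node. So the multiplicities do not decrease along the sequence, and are at most $m_i$. By criticality and \eqref{eq:DY}, every other vertex has depth at most $\alpha(E_i)-\ep$. Hence the last blow-up is free, $\alpha(E_i')=\alpha(E_i)-m_i^{-2}$, and $\ep\le m_i^{-2}$.

Let $v$ be a deepest vertex other than $E_i$. It was created by a free blow-up, so $m_v$ divides all later multiplicities, and $m_i^2\alpha(v)\in\Z$. Therefore $\alpha(v)\le\alpha(E_i')$. The first exceptional curve has depth $1$, while the second and third have depth less than $1$. So $E_i'$ is at least the fourth one, which proves (i).

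By \eqref{eq:DY}, $D_i$ is the divisor of the Mori model that keeps $E_i'$ in place of $E_i$. For $v\ne E_i,E_i'$ in $F_i$, we have $\alpha(v)\le\alpha(E_i')$, so $\alpha(E_i')-\alpha(E_i'\wedge v)$ is at least the length of an edge at $v$. This length is at least $1/(m_vm_i)$, which gives the bound in $F_i$. It follows that the non-zero coefficients of $D$ in $F_i$ are also at least $1/m_i$. As $D_i$ and $D$ agree outside $F_i$, (ii) follows. Finally, $\cE_j\le\cE_1$ and $F_i-\cE_1\ge\cE_2$ for the first two blow-ups in $F_i$, which gives (iii).
\end{proof}

\subsection{Lower bounds for slices}
We will use polarisations of the form
$$L=K_W+M\quad\text{with}\quad M^2=K_W^2.$$
This condition means that $\sigma=\frac12$. For any slice $N$, we then have
\begin{align}
G_\theta(N)&\ge G_0(N)=M\cdot N-\tfrac12N^2,\label{eq:G0}\\
G_\theta(N)&\ge Q\cdot P-\tfrac12P^2=\tfrac12Q^2-\tfrac12(P-Q)^2\quad\text{if }Q\le K_W+\theta A.\label{eq:GQ}
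\end{align}
In each case below, $H$ will be a class with $H^2=0$ and $H\cdot F=1$. By the Hodge index theorem, every class $\Theta$ on a higher model satisfies
\begin{equation}\label{eq:hodge}
\Theta^2\le2(\Theta\cdot F)(\Theta\cdot H).
\end{equation}
We write $x=N\cdot F$ and $y=N\cdot H$. Along a profile, $x$ is convex and starts at $0$. The \emph{slope} of a horizontal curve $C$ of degree $d$ is $s=H\cdot C/d$.

The divisors $Q$ will come from adjunction. Let $C$ be a horizontal curve on a ruled surface with canonical divisor $K$. Resolve its singularities by blowing up its multiple points $q$, including the infinitely near ones, of multiplicities $n_q\ge2$. Put $R_C=C-\sum(n_q-1)\cE_q$, the sum of the relative canonical divisor and the strict transform. On every higher model, $R_C$ is at most the sum of the relative canonical divisor and the strict transform of $C$. So $R_C\le A$ whenever that strict transform lies in $N$. If $g_C\ge1$ is the geometric genus of $C$, then
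$$R_C^2\ge C^2-\sum n_q(n_q-1)=2g_C-2-K\cdot C.$$
Hence $(K+\theta R_C)^2=K^2+2e_\theta(C)$, where
\begin{equation}\label{eq:e}
e_\theta(C):=\theta K\cdot C+\tfrac12\theta^2R_C^2\ \ge\ \big(\theta-\tfrac12\theta^2\big)K\cdot C+\theta^2(g_C-1).
\end{equation}

By Lemma \ref{lem:fibres}, $\ep\le m^{-2}$. We treat strict inequality and equality separately.

\subsection{The case $\ep<m^{-2}$}
Let $k=-K_W^2$, which is $8(g-1)$ plus the number of blow-ups. Set $H=D-\frac\ep2F$. It is non-negative on vertical curves. For a horizontal curve $C$ of degree $d$, write $D\cdot C=r\ep d$ with $r\ge0$, so that $s=\ep(r-\frac12)$. The section $S$ has $r=1$. For $C\ne S$,
\begin{equation}\label{eq:CDi}
0\le C\cdot D_i=\frac{C\cdot E_i}{m_i}-\Big(\frac1{m_i^2}-r\ep\Big)d,\qquad\text{so}\quad C\cdot E_i\ge\frac{(1-r)d}{m_i}.
\end{equation}
Let $\ell$ be the least common multiple of the $m_i$. Then $\ell^2\ep\in\Z$ by \eqref{eq:DY}, so $\ell>m$. Thus $\ell\ge2m$, some $m_i$ is smaller than $m$, and $m\ge3$.

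\begin{lemma}\label{lem:bad}
If $s<\ep/2$, then $K_W\cdot C\ge\frac{16}{15}k$. If $s<0$, then $K_W\cdot C\ge\frac43k$.
\end{lemma}

\begin{proof}
Here $r<1$, so $C\cdot E_i\ge1$, and $C\cdot E_i=1$ implies $C\cdot D_i<1/m_i$. We first show that $d\ge2m$. Choose $i$ with $m_i=m$. The claim is clear if $C\cdot E_i\ge2$. Otherwise $C$ is disjoint from $D_i$ by Lemma \ref{lem:fibres}, so $\ell$ divides $d$.

Next, $C\cdot(E_i+E_i')\ge2$ for every $i$. Indeed, if $C\cdot E_i=1$, then $C$ misses the other components of $F_i$, so $d=m_i\,C\cdot(E_i+E_i')$.

By \eqref{eq:identity} and \eqref{eq:hodge},
\begin{equation}\label{eq:KC}
K_W\cdot C\ge(2g-2)d+\sum_j\frac{c_j(d-c_j)}d-2ds.
\end{equation}
As $d\ge6$, we have $(2g-2)d\ge\frac43\cdot8(g-1)$, and each term with $2\le c_j\le d-2$ is at least $\frac43$. By Lemma \ref{lem:fibres}, this covers every term except perhaps the last one in each fibre. If $s<0$, then $C\cdot E_i>d/(2m_i)\ge1$, so it covers all terms. This proves the second statement.

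In general, choose $i$ with $m_i<m$. By \eqref{eq:CDi}, $c=C\cdot E_i$ satisfies $c\ge d(1/m_i-m_i/m^2)\ge2d/m^2$, and $c\le d/2$. So $c(d-c)/d\ge d/m^2\ge2ds$. This term absorbs the last term of \eqref{eq:KC}. Each fibre has at least five terms, so $K_W\cdot C\ge\frac43\cdot\frac45k$.
\end{proof}

\emph{The polarisation.} Let $Z$ be an effective divisor supported on the curves contracted in $Y$, and negative on each of them. For rational $t$ and $\eta>0$, set
$$M=tH-uF-\eta Z,\qquad2tu=k+\eta^2Z^2.$$
Then $M^2=K_W^2$. We take $t$ slightly smaller than $t_0=\sqrt{3k/\ep}$, and then $\eta$ small. Note that $t_0>3m$. At $t=t_0$ and $\eta=0$, we have $u=\ep t/6$. So our choice ensures that $u>0$ and
\begin{equation}\label{eq:margins}
6u<\ep(t+4),\qquad\frac{(\ep t-2u)^2}{8\ep}<\frac k6,
\end{equation}
with margins that persist as $\eta\to0$.

We check that $L=K_W+M$ is ample. It is positive on the contracted curves, where $K_W\ge0$, and $L\cdot E_i=t/m_i-1-O(\eta)>0$. Let $C$ be horizontal. If $r<1$, both $c_j$ and $d-c_j$ are at least $(1-r)d/m$. Since $m\ge3$, \eqref{eq:KC} gives for every $r$
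$$\frac{L\cdot C}d\ge\frac{2k}{3m}(1-r)_++\ep(t-2)\Big(r-\frac12\Big)-u-O(\eta).$$
The right-hand side is affine on $[0,1]$ and increasing for $r\ge1$. For $(t,\eta)=(t_0,0)$, it is positive at $r=1$. It is also positive at $r=0$, because $\ep t_0<\sqrt{3k}/m<k/m$. So $L-cF$ is nef for some $c>0$. Then $L^2\ge2c\,L\cdot F>0$, and $L$ is ample by the Nakai criterion.

\emph{Stability.} Every slice has $x\le L\cdot F=t-2$. Suppose first that all horizontal components of $N$ have slope at least $\ep/2$. Then $y\ge\ep x/2$, and $Z\cdot N\le cy$ for a constant $c$ depending only on $W$ and $Z$. By \eqref{eq:G0} and \eqref{eq:hodge},
$$G_\theta(N)\ge y(t-x-c\eta)-ux\ge f(x):=x\Big(\frac\ep2(t-x-c\eta)-u\Big).$$
For $x\le t-2$ and $\eta$ small, $\int_0^xf\ge\frac{x^2}{12}\big(\ep(t+4-3c\eta)-6u\big)\ge0$ by \eqref{eq:margins}.

Otherwise, let $C$ be a horizontal component of least slope $s<\ep/2$, so that $y\ge sx$. We claim that $G_\theta(N)\ge0$ for $\theta$ close to $1$, independently of $N$. Take $Q=K_W+\theta R_C$. By \eqref{eq:e}, $Q^2\ge-k+(2\theta-\theta^2)K_W\cdot C$. By Lemma \ref{lem:bad}, this is non-negative for $\theta\ge\frac34$. Put $z=x+\theta d$, so that
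$$(P-Q)\cdot F=t-z,\qquad(P-Q)\cdot H\le-(u+sz).$$
If $z\le t$, then \eqref{eq:GQ} and \eqref{eq:hodge} give
$$G_\theta(N)\ge\tfrac12Q^2+(t-z)(u+sz).$$
This is non-negative if $s\ge0$. If $s<0$, the second term is at least $(t-z)(u-\ep z/2)\ge-(\ep t-2u)^2/(8\ep)$. The first is at least $\frac k6-\frac23k(1-\theta)^2$, and \eqref{eq:margins} gives the claim.

If $z>t$, then $c'=(P\cdot F)/(Q\cdot F)$ lies in $[0,1)$. The classes $P$ and $Q$ lie in the closed positive cone, so $P\cdot Q\ge0$. By \eqref{eq:hodge}, $(P-c'Q)^2\le0$. Thus $\frac12P^2\le c'P\cdot Q\le P\cdot Q$, and the claim follows from \eqref{eq:GQ}.

Along a profile the supports increase. So $G_\theta\ge f(x)$ on an initial interval, and $G_\theta\ge0$ afterwards. Lemma \ref{lem:convex} and Proposition \ref{prop:criterion} prove Proposition \ref{prop:critical} in this case.

\subsection{The case $\ep=m^{-2}$}
Suppose that $m_1=m$, and contract $E=E_1$ to a point $p\in E_1'$ of a smooth surface $W_1$. From now on, $K$ denotes the canonical divisor of $W_1$ and $k=-K^2$. Curves, the divisors $R_C$ and the numbers $e_\theta(C)$ are taken on $W_1$.

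The divisor $H=D_1$ comes from $W_1$. It is effective and nef, with $H^2=0$ and $H\cdot F=1$. Its support consists of $S$ and all components of singular fibres other than $E_1',E_2,E_3,\dots$, and does not contain $p$. The components of $H$ span $H^\perp$. Moreover, $K$ is non-negative on the vertical ones, and $K\cdot S>0$.

Put $\kappa=K\cdot H$. By Lemma \ref{lem:fibres}, the numbers $H\cdot\cE_j$ on $W_1$ lie in $[1/m,1-1/m]$. So \eqref{eq:identity} gives
\begin{equation}\label{eq:kappa}
m\kappa\ge k/2.
\end{equation}
As $K-\kappa F\in H^\perp$, there is a constant $c$ such that $K-\kappa F+cH$ is numerically an effective divisor supported on $H$. Every horizontal curve $C\ne S$ of degree $d$ therefore satisfies
\begin{equation}\label{eq:KC2}
K\cdot C\ge\kappa d-c\,H\cdot C.
\end{equation}

Call a horizontal curve \emph{null} if $H\cdot C=0$. The section $S$ is null. Any other null curve is disjoint from $H$, so $C\equiv dH$ and $m$ divides $d$. Its normalisation ramifies over the base, so $g_C\ge2$. Null curves are pairwise disjoint, and at most one passes through $p$.

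\begin{lemma}\label{lem:null}
We have $e_1(S)>0$. Every null curve $C\ne S$ satisfies $e_1(C)>k/4$ and $e_1(S)+e_1(C)>k/2$.
\end{lemma}

\begin{proof}
The first two inequalities follow from \eqref{eq:e} and \eqref{eq:kappa}. For the last one, work on the resolution of $C$ used to define $R_C$, with canonical divisor $\tilde K$ and strict transform $\tilde C$. Let $Q=\tilde K+S+\tilde C=K+S+R_C$. Then $Q^2=-k+2e_1(S)+2e_1(C)$.

A vertical $(-1)$-curve on this resolution is either exceptional over $W_1$, or one of $E_1',E_2,\dots$ left untouched, or the strict transform of a smooth fibre. In the first two cases it meets $\tilde C$, and in the third it meets $S$. As $Q\cdot F=d-1>0$, the class $Q$ is non-negative on all vertical curves. By \eqref{eq:identity}, $(d-1)\tilde K\cdot Q+Q^2\ge0$. By adjunction, $Q^2-\tilde K\cdot Q=(2g-2)+(2g_C-2)>0$. Hence $Q^2>0$.
\end{proof}

\emph{The polarisation.} Choose $\tau>0$ slightly smaller than $\min(e_1(S),k/4)$, and set $\gamma=k/2-2\tau>0$. By Lemma \ref{lem:null}, $e_1$ is bounded below on null curves by a constant greater than $\tau$. We can also arrange that $e_1(C)>k/2-\tau=\tau+\gamma$ for the null curve through $p$, if there is one. Define $\xi>0$ by $\xi+\xi^2/2=\gamma$. We may assume that $\xi$ is rational.

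Let $Z$ be an effective divisor supported on the vertical components of $H$, and negative on each of them. For rational $t$ large and $\eta>0$ small, set on $W$
$$M=tH-uF-\eta Z-(1+\xi)E,\qquad tu=2\tau+\tfrac12\eta^2Z^2.$$
Then $M^2=-k-1=K_W^2$, and $0<u\le2\tau/t$. The class
$$L=K+tH-uF-\eta Z-\xi E$$
is positive on $S$ and on the vertical curves of $W$. Any other horizontal curve has $\mult_pC\le d/m$. By \eqref{eq:KC2}, the degree of $L$ on its strict transform is at least $(\kappa-\xi/m-u)d$ for $t$ large. Since $\xi<k/2\le m\kappa$, the class $L$ is ample as in the previous case.

\emph{Stability.} Put $d_0=4k/\kappa$. A horizontal curve that is not null has $H\cdot C\ge1/m$. By \eqref{eq:KC2}, there is thus $s_0>0$ such that all curves with slope in $(0,s_0)$ satisfy $d\ge2d_0$ and $K\cdot C\ge\kappa d/2$. Call a horizontal curve \emph{flat} if its slope is less than $s_0$.

Let $\theta\in[\frac12,1)$. If $C\ne S$ is flat and $d\ge2d_0$, put $\theta_C=d_0/d$. Then $e_{\theta_C}(C)\ge k$ by \eqref{eq:e}. The other flat curves are null. For them put $\theta_C=\theta$, so that $e_{\theta_C}(C)\ge\theta^2e_1(C)$. In all cases $\theta_C\le\theta$, and $\theta_Cd$ is bounded. Fixing $\theta$ close to $1$, we find $\tau'>\tau$ such that
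\begin{equation}\label{eq:flat}
e_{\theta_C}(C)\ge\tau'\ \text{ for all flat }C,\qquad e_{\theta_C}(C)\ge\tau'+\gamma\ \text{ if moreover }p\in C.
\end{equation}

Below, $c$ denotes constants independent of $t$, $\eta$ and the slice $N$. The terms $o(1)$ tend to zero, uniformly in $N$, as $t\to\infty$ and $\eta\to0$. Assume first that $x\le t-c_0$, where $c_0$ is a sufficiently large constant. There are three cases.

(a) \emph{No component of $N$ is flat.} Then $x\le y/s_0$, and $Z\cdot N$ and $E\cdot N$ are at most $cy$. By \eqref{eq:G0} and \eqref{eq:hodge},
$$G_\theta(N)\ge y(t-x-c)\ge s_0x(t-x-c)\ge0.$$
For $x\ge1$, this lower bound tends to infinity with $t$.

(b) \emph{A flat component $C$ passes through $p$.} Since $E+A\ge R_C$, we can take $Q=K+\theta_CR_C$ in \eqref{eq:GQ}. With $z=x+\theta_Cd\le t$, we have $(P-Q)\cdot F=t-z$ and $(P-Q)\cdot H\le-u-y$. As $tu=k/2-\gamma-o(1)$, \eqref{eq:flat} gives
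$$G_\theta(N)\ge e_{\theta_C}(C)-\frac k2+(t-z)(u+y)\ge\tau'-\frac{2\tau x}t-o(1).$$

(c) \emph{There is a flat component $C$, but none passes through $p$.} Then $E\cdot N\le cy$. Take $Q=K+E+\theta_CR_C$. As $E$ is orthogonal to $H$ and $F$, we may subtract $(\Theta\cdot E)^2$ from the right-hand side of \eqref{eq:hodge}. Since $(P-Q)\cdot E=1+\xi-E\cdot N$, we get
\begin{align*}
G_\theta(N)&\ge e_{\theta_C}(C)-\frac{k+1}2+(t-z)(u+y)+\frac12(1+\xi-E\cdot N)^2\\
&\ge e_{\theta_C}(C)-\frac k2+\gamma+(t-z)u+y(t-z-c)\ \ge\ \tau'-\frac{2\tau x}t-o(1).
\end{align*}

Finally, for any $x$, the choice $Q=K_W$ gives $G_\theta(N)\ge-(k+1)/2$. Fix $\tau''\in(\tau,\tau')$. For $t$ large and $\eta$ small, we have shown that every slice satisfies $G_\theta(N)\ge f(x)$, where
$$f(x)=\begin{cases}0&\text{if }0\le x\le1,\\ \tau''-2\tau x/t&\text{if }1<x\le t-c_0,\\ -(k+1)/2&\text{if }t-c_0<x\le t-2.\end{cases}$$
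For $1\le x\le t-c_0$, we have $\int_0^xf\ge(x-1)(\tau''-\tau)$. The last interval contributes a bounded amount. So $\int_0^xf\ge0$ for all $x$ when $t$ is large. Lemma \ref{lem:convex} and Proposition \ref{prop:criterion} conclude the proof of Proposition \ref{prop:critical}, and hence of Theorem \ref{theo:main}.\qed

\section{Discussion and perspectives}\label{sec:discussion}

\subsection{The remaining rational surfaces}
Theorems \ref{theo:main} and \ref{theo:toric} decide the existence of a cscK metric on every compact complex surface, except for the non-toric rational surfaces that do not dominate the del Pezzo surface of degree six. We do not classify these. Our proofs use $g\ge1$ in the bound $\sigma\ge-1$ and in the adjunction estimates. There is also a new phenomenon, as a rational surface may have several rulings. The construction of Example \ref{ex:tangent} over $\P^1$, with $e=1$ and $k=5$, gives a surface whose initial ruling has no blocking section, while the fourth exceptional curve is a blocking section of a second ruling.

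\subsection{The sign of the curvature and moduli}
The polarisations of Section \ref{sec:existence} satisfy $K_W\cdot L>0$, so the corresponding metrics have negative scalar curvature. This leaves the following questions.
\begin{enumerate}
\item Which of the surfaces in Theorem \ref{theo:main} (iii) carry a cscK metric of zero or positive scalar curvature?
\item In the case $\ep=m^{-2}$, the divisor $H$ need not be the fibre of a fibration. What are the limits of the cscK metrics as $t\to\infty$?
\end{enumerate}

\end{document}
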